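\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newenvironment{pf}{\medskip\noindent{\it Proof --- \ }}{\hfill\nobreak$\Box$\par\bigbreak}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}\newcommand{\OO}{\mathcal O}\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}\newcommand{\cA}{\mathcal A}\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}\newcommand{\fU}{\mathfrak U}
\newcommand{\fg}{\mathfrak g}\newcommand{\fp}{\mathfrak p}\newcommand{\fz}{\mathfrak z}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\U}{\mathrm U}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Sel}{\mathrm{Sel}^*}\newcommand{\sss}{\mathrm{ss}}\newcommand{\ob}{\mathrm{ob}}

\newtheorem{thm}[subsection]{Theorem}
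\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}

\title[The conjectures of Jannsen and Bloch--Kato]{On the conjectures of Jannsen and Bloch--Kato for regular Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

Let $K$ be a number field, $p$ a prime, and $V$ a $p$-adic representation of $G_K$ which comes from geometry and is pure of weight $w$. The Selmer group $H^1_f(K,V)$ classifies certain extensions of the trivial representation by $V$. If such an extension came from geometry it would carry a weight filtration, and for $w>0$ this filtration would split it.

\medskip\noindent{\bf Question:} Is it true that $H^1_f(K,V)=0$ when $w>0$?
\medskip

A positive answer is part of the conjectures of Bloch and Kato \cite{BK}. By global duality it gives the dimension of $H^1_f(K,V^*(1))$, which should be the order of vanishing of $L(V,s)$ at $0$. It also contains the conjecture of Jannsen \cite{Jan} that, for a smooth projective variety $X$ over $K$ and a large enough finite set of places $S$,
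$$H^2(G_{K,S},H^i(X_{\overline K},\Q_p)(j))=0\qquad\text{for all } j\geq i+2 .$$

The case $i=0$ is a theorem of Soul\'e \cite{Sou}, proved with algebraic $K$-theory. Most other results come from Euler systems. For a modular form, Kato \cite{Kato} treats the non-central critical twists, and the remaining twists up to a finite set which is not explicit. In higher rank, results such as \cite{LTXZZ} require both a self-duality and special cycles on a Shimura variety. Deformation theory has been used in two ways. Bella\"iche and Chenevier \cite{BC} construct Selmer classes by deforming reducible automorphic points. And the adjoint Selmer group, being a tangent space, can be studied directly: Chenevier \cite[\S 6]{Ch} did so with the infinite fern of unitary type, and its vanishing is now known in great generality \cite{NT,Th1,AHTW2}. Chenevier expected similar statements for a much larger class of Selmer groups.

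In this paper we answer the question for a large class of representations which need be neither adjoint, nor self-dual, nor ordinary, nor known to be automorphic. We make no hypothesis on their reduction modulo $p$. Our convention is that the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. A de Rham representation is {\it regular} if its Hodge--Tate weights at each embedding are distinct.

\medskip
{\bf Theorem A:} {\it Let $K$ be totally real or CM, let $X/K$ be smooth and projective, and let $W$ be a regular subquotient of $H^i(X_{\overline K},\overline\Q_p)$ of dimension $n$. Assume that $p>\max(i+1,16(n+1)^2)$, that $p$ is unramified in $K$, and that $X$ has good reduction above $p$. Then
$$H^2(G_{K,S},W(j))=0\qquad\text{for all } j\geq i+3 .$$}

This is Jannsen's prediction for $W$ at every twist $j\geq i+2$ except the first. It applies for instance to $H^3$ of a Calabi--Yau threefold with $h^{2,1}\leq 1$, and to all symmetric powers of an elliptic curve over a CM field, at ordinary and supersingular primes alike.

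Theorem A follows from a statement about Galois representations which also reaches twists close to the centre. Let $E$ be an imaginary CM field and $F$ its maximal totally real subfield. Call a representation of $G_E$ {\it admissible} if it is unramified almost everywhere, regular, and potentially diagonalizable above $p$ in the sense of \cite[\S 1.4]{BLGGT}. The last condition holds for crystalline representations which are ordinary or Fontaine--Laffaille. Say that $V$ has {\it Hodge weight} $w$ if its Hodge--Tate weights at conjugate embeddings are exchanged by $h\mapsto w-h$. As in \cite{Ch}, {\it of type $\U(n)$} means conjugate self-dual for a symmetric pairing.

\medskip
{\bf Theorem B:} {\it Let $V$ be an admissible representation of $G_E$ of dimension $n$, absolutely irreducible on $G_{E(\mu_{p^\infty})}$. Assume that $p>16(n+1)^2$ and $E\not\subset F(\mu_p)$. Then $H^1_f(E,V)=0$ in each of the following cases:
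\begin{itemize}
\item[(a)] all the Hodge--Tate weights of $V$ are $\geq 2$;
\item[(b)] $V$ has Hodge weight $w\geq 2$, neither $0$ nor $1$ is a Hodge--Tate weight, and no two Hodge--Tate weights at the same embedding differ by $w-1$;
\item[(c)] $V$ is the twist of a representation of type $\U(n)$ by an algebraic character of weight $w\geq 2$, and $0$ is not a Hodge--Tate weight.
\end{itemize}}

Case (c) supplies the twist $j=i+2$ in the irreducible polarized case. A variant for Rankin--Selberg products, which need not be regular, is given in Theorem~\ref{RS}. For automorphic representations we obtain the following.

\medskip
{\bf Theorem C:} {\it Let $\Pi$ be any regular algebraic cuspidal automorphic representation of $\GL_n(\mathbb A_E)$. For all but finitely many $p$, the following holds for every Tate twist $V$ of $r_p(\Pi)$. If $V$ satisfies {\rm (a)}, or is irreducible and satisfies {\rm (b)} or {\rm (c)}, then
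$$H^1_f(E,V)=0\qquad\text{and}\qquad \dim H^1_f(E,V^*(1))=\mathrm{ord}_{s=0}L(V,s).$$}

For a Bianchi form of weight $k$, base change or not, the twists have Hodge--Tate weights $\{m,m+k-1\}$. Condition (b) then holds for all the twists of weight $\geq 2$, critical or not, except $m=0,1$.

Let us explain the proof. From a nonzero class in $H^1_f(E,V)$ we build a reducible, uniserial representation $\rho$ of type $\U(N)$ which is not pure. When $V$ has no self-duality, we glue the given extension to its conjugate dual by a class of Kummer type, ramified at auxiliary primes. We then show that $\rho$ is essentially automorphic for a definite unitary group, which is absurd.

The main new tool is a variant of the Taylor--Wiles method. At an auxiliary prime $v$ we allow an arbitrary Frobenius $\phi_v$, and we impose on a generator $\sigma_v$ of tame inertia the relation
$$\rho(\sigma_v)=1+z_v\,\rho(\phi_v),\qquad z_v\ \text{a scalar}.$$
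On the automorphic side this twists the diamond operators by Hecke operators. It yields a free $\OO[[z_v]]$-module deforming the space of forms {\it without level at $v$}, at any maximal ideal (\S\ref{secaut}). On the Galois side it kills the obstructions which lie in the associative algebra spanned by the image of $\rho$ (\S\ref{secgal}). A dimension count then shows that our $\rho$ is a limit of irreducible representations of this kind (\S\ref{secsm}). The sign of the weight enters here. We call such a degeneration a {\it smoothing} of $\rho$, and the key result is the following (Theorem~\ref{thmD}).

\medskip
{\bf Theorem D:} {\it An admissible, non-resonant representation of type $\U(N)$ which has a smoothing is pure of weight $0$, provided that $p>4N^2$ and $E\not\subset F(\mu_p)$.}
\medskip

Several ideas are borrowed. Bounding a reducible locus to force an irreducible deformation goes back to Skinner and Wiles \cite{SW}. Patching with ultrafilters is due to Scholze \cite{Sch} and was adapted to residually reducible situations in \cite{Pan,NT}; we use the ultraprimes of Sweeting \cite{Swe}. Lifting in spite of obstructions of bounded exponent is the theme of \cite{FKP}. Thorne \cite{Th2} observed, for $\GL_2$, that such an exponent can be made independent of the base field and then beaten with Moret-Bailly's theorem. The tensor product of \S\ref{seeds} is Harris's trick, in the form used in \cite{BLGGT,CEG}.

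The method has limits. It needs $\rho$ to be regular, which is the source of all the conditions on Hodge--Tate weights. In particular we do not obtain $j=i+2$ in Theorem A for a general $W$. We also say nothing about the weights $w=0,1$.

\section{Galois representations of type $\U(N)$ and their smoothings}

\subsection{Conventions}\label{conv}
Put $d=[F:\Q]$ and fix a complex conjugation $c$. The prime $p$ is odd and $E\not\subset F(\mu_p)$. Coefficients lie in a finite extension $L$ of $\Q_p$ with integers $\OO$, which we enlarge freely. Irreducible means absolutely irreducible. We write $V^\bot$ for the conjugate dual of $V$, and $\cG_N=\GL_N\rtimes\Gal(E/F)$, where $c$ acts by $g\mapsto{}^tg^{-1}$.

Our groups $\Gamma$ come with a homomorphism to $\Gal(E/F)\times\Z_p^\times$ with open image, as $G_F$ does. The second component is called $\epsilon$. We write $\Gamma^E$ for the kernel of the first component and $\Gamma^\infty$ for the kernel of both. Thus $G^\infty=G_{E(\mu_{p^\infty})}$.

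A representation {\it of type $\U(N)$} is a continuous homomorphism $\Gamma\to\cG_N(A)$ over $\Gal(E/F)$. Its trace, Jordan--H\"older factors and weights are those of its restriction to $\Gamma^E$. The group $\Gamma$ acts on $\fg=M_N$, and a complex conjugation acts by $X\mapsto -P\,{}^t\!XP^{-1}$ with $P$ symmetric. The span of the image of $\Gamma^\infty$ is a $\Gamma$-stable subalgebra of $\fg$. By Clifford theory, an irreducible representation $W$ of $\Gamma^E$ is reducible on $\Gamma^\infty$ if and only if $W\simeq W\otimes\nu$ for a character $\nu\neq1$ of $\Gamma^E/\Gamma^\infty$.

Algebraic characters $\psi$ with $\psi\psi^c=\epsilon^a$ exist with any Hodge--Tate weights allowed by this relation \cite[Lemma A.2.5]{BLGGT}. Fix $\psi_0$ with $\psi_0\psi_0^c=\epsilon$. A representation $\rho$ of type $\U(N)$ is {\it automorphic} if $\rho\otimes\psi_0^{1-N}$ is attached to a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_N(\mathbb A_E)$. It is then pure of weight $0$, also at the ramified places prime to $p$, and it lies in a totally odd polarized compatible system \cite[Thm. 2.1.1]{BLGGT}.

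\begin{lemma}\label{samered}
Let $\rho,\rho'$ be of type $\U(N)$ over $L$, with isomorphic residual semisimplifications. After conjugation they take values in $\cG_N(\OO)$ and have the same reduction.
\end{lemma}

\begin{pf}
Let $\lambda$ be a uniformizer and $\Lambda$ a maximal stable lattice on which the pairing is integral. Then $\lambda\Lambda^*\subset\Lambda$, so $\Lambda+\lambda^{1/2}\Lambda^*$ is self-dual. Rescale it by small fractional powers of $\lambda$ along a self-dual lift of a maximal stable isotropic flag of its reduction. The new reduction is semisimple. Finally, two symmetric pairings on the same module differ by a self-adjoint automorphism. This automorphism has a square root which is a polynomial in it, so the pairings are isometric.
\end{pf}

A {\it harmless base change} replaces $F,E$ by $F',EF'$, where $F'$ is totally real and linearly disjoint from a finite extension of $F$ that we may take as large as we like. The finitely many representations in play, $\epsilon$ included, always factor through a topologically finitely generated, virtually pro-$p$ quotient of $G_F$. Its Frattini subgroup is open, so a harmless base change does not alter their joint image. There are solvable harmless base changes with arbitrarily large completions at any finite set of finite places \cite[Lemma 4.1.2]{CHT}.

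\subsection{Local conditions}\label{local}
Let $S$ be a finite set of finite places of $F$, strictly containing the set of places above $p$. We call $S$ {\it adapted} to some representations if they and $\psi_0$ are unramified outside $S$, crystalline above $p$ and unipotently ramified elsewhere, if the places of $S$ split in $E$, if $E/F$ is unramified at all finite places, and if $d$ is even. For potentially crystalline representations this can be arranged by a harmless base change. For $v\in S$ we fix a decomposition group $D_v\subset G_E$.

Let $r:D_v\to\GL_N(\OO)$ be such a local representation and let $R_v$ be the lifting ring of $\bar r$. Let $\fU_v(r)\subset\mathrm{Spec}\,R_v[1/p]$ be the locus of lifts {\it of the same type} as $r$. This means crystalline with the same weights if $v|p$, and isomorphic to $r$ on inertia if $v\nmid p$. It is a regular locally closed subscheme, and its tangent vectors are the cocycles with class in $H^1_f$. For $v|p$ this is proved in \cite{Kis}. For $v\nmid p$ the monodromy runs over an orbit and the Frobenius over a coset of its centralizer, so the dimension is $N^2=\dim R_v[1/p]$.

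We write $r\sim r'$ if $r$ and $r'$ lie on the same geometric component of $\fU_v(r)$. This relation is compatible with restriction and tensor products. If $\bar r$ is trivial, then $r\sim grg^{-1}$ for all $g\in\GL_N(\OO)$ \cite[Lemma 1.2.2]{BLGGT}. If $v\nmid p$ and $r$ is pure, then $H^1=H^1_f$ for $\mathrm{ad}\,r$, so $\fU_v(r)$ is an open subscheme near $r$.

For a representation $M$ of $G_F$ which is de Rham above $p$, put
$$\chi(M)=\#\{\text{negative Hodge--Tate weights of }M\}-\sum_{v|\infty}\dim M^{c_v},$$
the weights being counted over all embeddings of $F$. This is the sum over all places of $\dim H^1_f-\dim H^0$, and it is additive in $M$. If $\rho$ is regular of type $\U(N)$, then both terms equal $dN(N-1)/2$ for $M=\fg$, so $\chi(\fg)=0$.

\subsection{Statement of the theorem}
A representation of $\Gamma^E$ is {\it non-resonant} if its Jordan--H\"older factors are irreducible on $\Gamma^\infty$, and if there is an integer $w\geq2$ such that any two factors isomorphic on $\Gamma^\infty$ differ by a finite order character times a power of $\epsilon^w$. In particular no two factors differ by $\epsilon$.

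\begin{definition}
A {\rm smoothing} of $\rho:G_F\to\cG_N(\OO)$ consists of a profinite group $\Gamma$ surjecting onto $G_F$, liftings to $\Gamma$ of the decomposition groups at the finite places, and a representation $\varrho:\Gamma\to\cG_N(\OO[[s]])$. If $\hat\cE$ denotes the $L[[s]]$-span of $\varrho(\Gamma^\infty)$, we require that:
\begin{itemize}
\item[(S1)] $\varrho(0)=\rho$ and $\hat\cE[1/s]=M_N(L(\!(s)\!))$;
\item[(S2)] $\varrho$ maps the kernel of $\Gamma\to G_F$ into $1+s\hat\cE$;
\item[(S3)] $\varrho$ is unramified almost everywhere, and on an open subgroup of each decomposition group all its fibres have the same type as $\rho$.
\end{itemize}
\end{definition}

Thus $\varrho$ need not be a Galois representation, but it is one modulo $1+s\hat\cE$. By Nakayama's lemma, a smoothing remains one after a harmless base change. After rescaling $s$, it also survives a change of lattice in $\rho$.

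\begin{thm}\label{thmD}
Let $\rho$ be admissible, non-resonant and of type $\U(N)$, with $N\geq2$ and $p>4N^2$. If $\rho$ has a smoothing, then $\rho$ is pure of weight $0$ at almost all places.
\end{thm}

The next two sections provide the Galois and the automorphic ingredients. The proof is completed in \S\ref{secend}.

\section{Deformations at Taylor--Wiles ultraprimes}\label{secgal}

\subsection{The groups $\Gamma_Q$}
Fix a regular $\rho:G_F\to\cG_N(\OO)$ and an adapted $S$. Let $K_0$ be the extension of $E(\mu_p)$ cut out by $\bar\rho$. Fix a non-principal ultrafilter on $\mathbb N$; limits and the words ``almost all $j$'' refer to it.

An {\it ultraprime} $v$ is a sequence of places $v_j\notin S$ of $F$, split in $E$, whose norms tend to $1$ in $\Z_p$, together with choices of a Frobenius lift and of a generator of tame inertia at $v_j$. Let $Q$ be a finite set of distinct ultraprimes. Let $\Gamma_{Q,j}$ be the Galois group over $F$ of the maximal pro-$p$ extension of $K_0$ unramified outside $S$ and the $v_j$. Its number of generators is bounded in $j$. Hence so is the order of its quotient by the $k$-th Frattini subgroup of the image of $G_{K_0}$. We let $\Gamma_Q$ be the inverse limit over $k$ of the ultraproducts of these finite quotients.

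This profinite group is topologically finitely generated. A homomorphism from $\Gamma_Q$ to a finite group is the same as a sequence of homomorphisms from the $\Gamma_{Q,j}$, given for almost all $j$. The group $\Gamma_Q$ receives the $D_v$ for $v\in S$ and the complex conjugations. For $v\in Q$ it contains commuting elements $\phi_v,\sigma_v\in\Gamma_Q^\infty$, and we put $D_v=\phi_v^{\hat\Z}\times\sigma_v^{\Z_p}$. If $Q\subset Q'$, then $\Gamma_Q$ is the quotient of $\Gamma_{Q'}$ by the $\sigma_v$ with $v\notin Q$. The group $\Gamma_\emptyset$ is a quotient of $G_F$. By Chebotarev's theorem, every element of $\Gamma_Q^\infty$ is the Frobenius of a new ultraprime.

\begin{lemma}\label{PT}
Let $1\to M\to\tilde H\to H\to1$ be an extension of profinite groups, with $M$ abelian and pro-$p$. Let $r:\Gamma_Q\to H$ be a homomorphism, and let $\tilde r_v$ be lifts of $r|_{D_v}$ for $v\in S\cup Q$. There is a character $\ob$ of $H^1(\Gamma_Q,M^\vee(1))$, functorial in the extension, which vanishes if and only if $r$ has a lift that is $M$-conjugate to $\tilde r_v$ on each $D_v$. Modifying the $\tilde r_v$ by cocycles $c_v$ changes $\ob$ by the sum of the local Tate pairings with the $c_v$.
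\end{lemma}

\begin{pf}
Suppose first that $M$ is finite. For each $j$ the obstruction lies in compactly supported $H^2$, and the statement is Poitou--Tate duality. All the groups involved have order bounded in $j$, so we may pass to the ultraproduct. The general case follows by compactness.
\end{pf}

By choosing lattices, the lemma also holds when $M$ is an $L$-vector space, with $M^*$ in place of the Pontryagin dual $M^\vee$. The Greenberg--Wiles formula passes to $\Gamma_Q$ in the same way. Suppose that $v\in Q$ and that $\sigma_v$ acts trivially on $M$. Then a class $x$ orthogonal to the unramified classes at $v$ is unramified, and its pairing with $c_v$ is a unit multiple of $\langle c_v(\sigma_v),x(\phi_v)\rangle$.

\subsection{The spaces $Y_Q$}
Let $R_Q$ be the universal lifting ring of $\bar\rho$ for $\Gamma_Q$. Let $Y_Q$ be the locally closed subscheme of $\mathrm{Spec}\,R_Q[[z_v,\,v\in Q]][1/p]$ of pairs $(r,z)$ such that $r|_{D_v}\in\fU_v(\rho)$ for $v\in S$ and
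\begin{equation}\label{TW}
r(\sigma_v)=1+z_v\,r(\phi_v)\qquad\text{for } v\in Q.
\end{equation}
For $Q\subset Q'$, the space $Y_Q$ is the closed subscheme of $Y_{Q'}$ on which the new $z_v$ vanish.

Let $y=(r,z)$ be an $L$-point, and let $\cA\subset\fg$ be a $\Gamma_Q$-stable subalgebra containing $r(\Gamma_Q^\infty)$. Let $Z_Q(\cA)$ be the space of cocycles $\Gamma_Q\to\cA$ subject to two conditions. At $v\in S$ their class lies in $H^1_f$. At $v\in Q$ they come, through \eqref{TW}, from a first order deformation of $(r(\phi_v),z_v)$ in $\cA^\times\times L$; such local cocycles form a space of dimension $\dim\cA+1$. Let $\Sel_Q(\cA)\subset H^1(\Gamma_Q,\cA^*(1))$ be the dual Selmer group. The Greenberg--Wiles formula reads
\begin{equation}\label{GW}
\dim Z_Q(\cA)-\dim\Sel_Q(\cA)=\dim\cA+\chi(\cA)+|Q|-\dim H^0(\Gamma_Q,\cA^*(1)).
\end{equation}
The local conditions are smooth. So by Lemma~\ref{PT}, the completed local ring of $Y_Q$ at $y$ has $\dim Z_Q(\fg)$ generators and at most $\dim\Sel_Q(\fg)$ relations. If $r$ is non-resonant, then $H^0(\Gamma_Q,\fg(1))=0$, and we obtain:
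\begin{equation}\label{krull}
\text{every component of $Y_Q$ through $y$ has dimension}\ \geq N^2+|Q|.
\end{equation}

\subsection{Killing the dual Selmer group}\label{killing}
Let $A$ be a complete noetherian local $\OO$-algebra, flat and with finite residue field. Let $H\subset\cG_N(A)\times\Z_p^\times$ be a closed subgroup whose specialization at every maximal ideal of $A[1/p]$ is non-resonant. Let $\cE\subset M_N(A)$ be the $A$-span of $H^\infty$, and put $H_n=H/(H^\infty\cap(1+p^n\cE))$. If a group $\Gamma$ maps to $H_n$, then each $g\in\Gamma^\infty$ has an image $[g]$ in $\cE/p^n$.

\begin{lemma}\label{detect}
There is an integer $\kappa\geq0$, depending only on $A$ and $H$, with the following property. Let $\Gamma$ be a profinite group surjecting onto $H_n$, let $D$ be a discrete $A/p^n$-module, and let $x:\Gamma\to\Hom_A(\cE,D)(1)$ be a cocycle. If $x(g)([g])=0$ for all $g\in\Gamma^\infty$, then $p^\kappa x$ is a coboundary.
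\end{lemma}

\begin{pf}
For $h=u\gamma$ with $u\in\cE^\times$ and $\gamma\in H^E$, put
$$a_h=\det\big(\epsilon(\gamma)-\mathrm{Ad}(h)^{\otimes2}\,\big|\,M_N(A)^{\otimes 2}\big).$$
Fix a maximal ideal of $A[1/p]$. By non-resonance there are $\gamma$, with $\epsilon(\gamma)$ of infinite order, and $u$ in the span of $H^\infty$ at this point, such that the eigenvalues of $u\gamma$ are powers of $\epsilon(\gamma)^w$. For these the determinant is nonzero. By Zariski density it is nonzero for some $u\in1+p\cE$. Hence the ideal generated by the $a_h$ contains a power $p^{\kappa_0}$.

By the Cayley--Hamilton theorem, $a_h$ is a multiple of $h-1$ in the algebra $A[h]$ acting on $\Hom_A(\cE\otimes_A\cE,D)(1)$. The same holds on its direct summand $M=\Hom_A(\cE,D)(1)$.

Make $M$ an $\cE$-bimodule by $(afb)(y)=f(bya)$, and put $\delta(g)=x(g)[g]$ for $g\in\Gamma^\infty$. The cocycle relation becomes $\delta(gg')=\delta(g)[g']+[g]\delta(g')$, and the hypothesis becomes $\delta(g)(1)=0$. Evaluating the first identity at $1$ gives
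$$\delta(g)([g'])=-\delta(g')([g]).$$
The $[g']$ span $\cE/p^n$. So $\delta(g)$ depends only on $[g]$, and linearly: $\delta$ extends to a derivation $\cE\to M$.

Modulo inner derivations, $\delta$ is fixed by $\Gamma^E$ because $x$ extends to $\Gamma^E$. It is fixed by $\cE^\times$ because inner automorphisms act trivially on Hochschild cohomology. Its class is therefore killed by every $a_h$, so $p^{\kappa_0}x$ is a coboundary on $\Gamma^\infty$.

On $\Gamma^E$, the class of $p^{\kappa_0}x$ thus comes from $H^1(\Gamma^E/\Gamma^\infty,M^{\Gamma^\infty})$. The group $\Gamma^E/\Gamma^\infty$ is abelian and $\cE^\times$ acts trivially on $M^{\Gamma^\infty}$. So every $h$ acts trivially on this $H^1$, which is killed by $p^{\kappa_0}$. As $p$ is odd, $\kappa=2\kappa_0$ works.
\end{pf}

\begin{cor}\label{kill}
Let $y=(r,z)\in Y_Q(L)$ with $r$ non-resonant. Let $\cA$ be the span of $r(\Gamma_Q^\infty)$, and let $\Omega\subset\Gamma_Q^\infty$ be dense. There is $Q'\supset Q$, with new Frobenius elements in $\Omega$, such that $\Sel_{Q'}(\cA)=0$. If $\cA=\fg$, then $Y_{Q''}$ is regular of dimension $N^2+|Q''|$ at $y$ for all $Q''\supset Q'$.
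\end{cor}

\begin{pf}
At a new prime we have $z_v=0$. The local condition is then spanned by the unramified cocycles and by the cocycle sending $\sigma_v$ to $r(\phi_v)$. So $\Sel_{Q'}(\cA)$ consists of the $x\in\Sel_Q(\cA)$ with $x(\phi_v)(r(\phi_v))=0$ for all new $v$. Apply the proof of Lemma~\ref{detect} with $A=\OO$ and $D=L$. It shows that a nonzero class fails this condition at some element of $\Gamma^\infty_Q$, hence at some element of $\Omega$.
\end{pf}

\subsection{Lifting approximate representations}
Keep $A,H,\cE,\kappa$ as in \S\ref{killing}. Let $\cN$ be the normalizer of $\cE$ in $\cG_N(A)$. Let $J\subset A$ be an ideal such that $J\otimes_A\cE\to J\cE$ is bijective, and put $\cN_a=\cN/(1+p^aJ\cE)$. The point of the next statement is that $\kappa$ does not depend on $F$.

\begin{prop}\label{lift}
Let $n>2\kappa$, and let $r:\Gamma_Q\to\cN_n$ be such that $(r,\epsilon)$ induces a surjection $\Gamma_Q\to H_n$. Suppose that \eqref{TW} holds in $\cN_n$ for some $z_v\in p^nA$. Suppose also that lifts $r_v:D_v\to\cN$ of $r|_{D_v}$ are given for $v\in S$. Let $\Omega\subset\Gamma_Q^\infty$ be dense.

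Then there are $Q'\supset Q$, with new Frobenius elements in $\Omega$, a homomorphism $\tilde r:\Gamma_{Q'}\to\cN$, and elements $\tilde z_v\in A$ satisfying \eqref{TW}, such that:
\begin{itemize}
\item[(i)] $\tilde r=r$ in $\cN_{n-\kappa}$;
\item[(ii)] $\tilde z_v\equiv z_v\bmod p^{n-\kappa}J$, where $z_v=0$ for $v\notin Q$;
\item[(iii)] for $v\in S$, $\tilde r|_{D_v}$ is conjugate to $r_v$ under $1+p^{n-\kappa}J\cE$.
\end{itemize}
\end{prop}

\begin{pf}
Put $M=J\cE/p^{\kappa+1}J\cE$, so that $M^\vee=\Hom_A(\cE,D)$ with $D=(J/p^{\kappa+1}J)^\vee$. The $A$-module $H^1(\Gamma_Q,M^\vee(1))$ is artinian. By Lemma~\ref{detect} we can therefore choose finitely many new ultraprimes, with $\phi_v\in\Omega$, such that $p^\kappa$ kills
$$\Sigma=\{x\in H^1(\Gamma_Q,M^\vee(1)):\ x(\phi_v)([\phi_v])=0\ \text{for all new } v\}.$$

Suppose that $(r,z)$ has been constructed on $\Gamma_{Q'}$ with values in $\cN_a$, for some $a\geq n$. Choose local lifts to $\cN$ as follows. For $v\in S$ take the appropriate conjugate of $r_v$. For $v\in Q'$ take any lift $\Phi_v\in\cE^\times$ of $r(\phi_v)$, and send $\sigma_v$ to $1+z_v\Phi_v$.

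The extensions $\cN_{a+\kappa+1}\to\cN_a$ and $\cN_{a+1}\to\cN_{a-\kappa}$ both have kernel $M$, since $a-\kappa>\kappa$. The natural map from the first to the second is multiplication by $p^\kappa$ on $M$. So the obstruction $\ob$ for the second extension vanishes on $\Sigma$.

For $v\in Q'$ we may multiply $\Phi_v$ by any element of $1+p^{a-\kappa}J\cE$, and add to $z_v$ any element of $p^{a-\kappa}J$. Since $z_v\in p^{\kappa+1}A$, the first operation changes the local lift in $\cN_{a+1}$ by an arbitrary unramified cocycle. The second changes it by a cocycle sending $\sigma_v$ to an arbitrary element of $J[\phi_v]$. A class in $H^1(\Gamma_{Q'},M^\vee(1))$ orthogonal to all these cocycles lies in $\Sigma$. Hence one of these modifications cancels $\ob$.

By Lemma~\ref{PT} we obtain a solution in $\cN_{a+1}$ which agrees with the previous one in $\cN_{a-\kappa}$. The solutions, the $z_v$ and the conjugating elements converge as $a\to\infty$.
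\end{pf}

\section{A free deformation of the space of automorphic forms}\label{secaut}

\subsection{The setting}\label{autset}
Let $\rho_0:G_F\to\cG_N(\OO)$ be irreducible and automorphic, with $p>N$, and let $S$ be adapted. Let $G/F$ be the unitary group in $N$ variables which is compact at infinity and quasi-split at the finite places. We use the following facts (\cite{Lab}, \cite[\S 2]{Gue}, \cite[Thm. 2.1.1]{BLGGT}).

Every automorphic representation $\pi$ of $G$ has a base change to $\GL_N(\mathbb A_E)$, which is an isobaric sum of conjugate self-dual discrete representations. It also has a semisimple Galois representation, which we twist by $\psi_0^{N-1}$ and call $\rho_\pi$. At split places prime to $p$, $\rho_\pi$ is compatible with the local Langlands correspondence up to semisimplification. It is crystalline above $p$ if $\pi$ is unramified there, with weights given by $\pi_\infty$. If a constituent of the base change is not cuspidal, then two factors of $\rho_\pi$ differ by $\epsilon$; otherwise $\rho_\pi$ is pure of weight $0$. Finally, $\rho_0=\rho_{\pi_0}$ for some $\pi_0$ unramified above $p$ and outside $S$.

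Choose a level $U$ which is hyperspecial above $p$ and outside $S$. Take it so small at the other places that $\pi_0^U\neq0$ and that $U$ acts freely on $G(F)\backslash G(\mathbb A_F^\infty)$. For $U'\subset U$, let $\cS(U')$ be the $\OO$-module of automorphic forms of level $U'$ and weight $\pi_{0,\infty}$, localized at $\mathrm{tr}\,\bar\rho_0$. Let $Q$ be any finite set of ultraprimes, and put $\Lambda=\OO[[z_v,\,v\in Q]]$.

\begin{prop}\label{free}
There are a finite free $\Lambda$-module $\cM$, a commutative $\Lambda$-algebra $\T\subset\End_\Lambda(\cM)$, and a continuous pseudocharacter $T=T^\bot:\Gamma_Q^E\to\T$ whose values generate $\T$, such that:
\begin{itemize}
\item[(i)] $\cM/(z_v)_{v\in Q}\cM=\cS(U)$, with $T$ acting by the usual pseudocharacter;
\item[(ii)] $T(\sigma_v\phi_v^k)=T(\phi_v^k)+z_vT(\phi_v^{k+1})$ for $v\in Q$ and $k\geq0$;
\item[(iii)] if $C$ is an artinian quotient of $\T[1/p]$, and if $r:\Gamma_Q^E\to\GL_N(C)$ has trace $T$ and spans $M_N(C)$, then $r$ is crystalline above $p$.
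\end{itemize}
\end{prop}

\begin{pf}
Fix $j$, and let $a=a_j$ be maximal such that the norms $q$ of all the $v_j$ are $\equiv1\bmod p^{2a}$. Then $a_j\to\infty$. At each $v_j$, let $I$ be the Iwahori subgroup and let $I_1$ be the kernel of $I\to(\Z/p^a)^N$. This defines levels $U_1\subset U_0\subset U$. The module $\cS(U_1)$ is free over $\OO[\Delta]$, where $\Delta=U_0/U_1$, and the trace identifies its coinvariants with $\cS(U_0)$.

The Hecke algebra of $I_1$ has a basis $T_w$ indexed by $(\Z\times\Z/p^a)^N\rtimes\mathfrak S_N$. It is presented by the braid relations and by
$$T_s^2=q+\Big(\sum_{u\in\F_q^\times}T_{\check\alpha(u)}\Big)T_s$$
for the simple affine reflections $s$, with coroot $\check\alpha$ \cite{Vig}. The sum is divisible by $(q-1)/p^a$, hence by $p^a$. So modulo $p^a$ this Hecke algebra is the group algebra. Its Bernstein elements, normalized with $q^{1/2}\equiv1$, become the elements of $(\Z\times\Z/p^a)^N$.

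By local class field theory, the Bernstein elements give $N$ characters $t_{v,i}$ of the Weil group at $v_j$, with values in commuting automorphisms of $\cS(U_1)$. We twist them all by the same unramified character so that local-global compatibility reads
\begin{equation}\label{lgc}
T_j(g)=\textstyle\sum_it_{v,i}(g).
\end{equation}
Here $T_j$ is the pseudocharacter acting on $\cS(U_1)$. The $t_{v,i}(\sigma_v)$ form a basis of $\Delta$. Modulo $p^a$, the group $W=\mathfrak S_N^Q$ acts on $\cS(U_1)$, commutes with $T_j$ and permutes the $t_{v,i}$.

Let $B$ be a finite quotient of $\Lambda$. For almost all $j$ we have $p^aB=0$ and $(1+z_vX)^{p^a}=1$ in $B[X]$. The operators
$$t_{v,i}(\sigma_v)\,\big(1+z_v\,t_{v,i}(\phi_v)\big)^{-1}$$
then define a {\it new} action of $\Delta$ on $\cS(U_1)\otimes B$. It is normalized by $W$, and it agrees with the old action modulo the $z_v$. For the new action, $\cS(U_1)\otimes B$ is still free over $B[\Delta]$: it is free over $B$, and it is free over the group algebra modulo $\mathfrak m_B$.

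Let $\cM_{B,j}$ be the $W$-invariants in the coinvariants for the new action. As $p\nmid|W|$, this is a free $B$-module, and its formation commutes with quotients of $B$. When the $z_v$ vanish, the projector onto the $W$-invariants is the projector of $\cS(U_0)\otimes B$ onto $\cS(U)\otimes B$. So the rank of $\cM_{B,j}$ is that of $\cS(U)$.

Let $\cM$ be the inverse limit over $B$ of the ultraproducts of the $\cM_{B,j}$. On $\cM_{B,j}$, the pseudocharacter $T_j$ takes values in a ring of bounded order. The Cayley--Hamilton identity and the Nagata--Higman theorem then bound the exponent and the nilpotency class of $G_{K_0}$ modulo its kernel. So the $T_j$ define a pseudocharacter $T$ of $\Gamma_Q^E$. Property (i) has just been seen, and (ii) follows from \eqref{lgc}.

For (iii), let $C^0$ be the image of $\T$ in $C$. The trace pairing identifies the lattice $\Z_p[r(\Gamma_Q^E)]$ with the span of the translates of $T:\Gamma_Q^E\to C^0$. Consider the image of this span in the functions with values in $C^0/p^k$. For almost all $j$, it is a quotient of the span of the translates of $T_j$, which is a lattice in a crystalline representation with weights in a fixed interval. By Liu's theorem \cite{Liu}, a lattice all of whose finite quotients have this property is crystalline. Hence so is $r$.
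\end{pf}

\begin{thm}\label{RT}
Assume that $\rho_0(\phi_v)$ has distinct eigenvalues for all $v\in Q$, and that $Y_Q$ is regular of dimension $N^2+|Q|$ at $(\rho_0,0)$. Let $(\rho,0)$ be an $L$-point of the irreducible component of $Y_Q$ through $(\rho_0,0)$. Then $\rho^{\sss}=\rho_\pi$ for an automorphic representation $\pi$ of $G$.
\end{thm}

\begin{pf}
Let $\hat\T$ be the completion of $\T[1/p]$ at $(\mathrm{tr}\,\rho_0,0)$. It is finite over $L[[z_v]]$ and acts faithfully on a nonzero free $L[[z_v]]$-module, so it has dimension $|Q|$.

As $\rho_0$ is irreducible, $T$ is the trace of a deformation $r$ of $\rho_0$ to $\hat\T$. It is of type $\U(N)$ because $T=T^\bot$. It satisfies the local conditions above $p$ by (iii), and at the other places of $S$ because $\rho_0$ is pure. The matrix $r(\sigma_v)-1-z_vr(\phi_v)$ commutes with the regular semisimple matrix $r(\phi_v)$, and by (ii) it is orthogonal to the powers of $r(\phi_v)$. So it vanishes.

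Thus $\hat\T$ is a quotient of the unframed version of $\hat\OO_{Y_Q,(\rho_0,0)}$. That ring is regular of dimension $|Q|$, so the two rings are equal.

Let $R^{\rm ps}$ be the universal deformation ring of the pseudocharacter $\mathrm{tr}\,\bar\rho_0$ of $\Gamma_Q^E$. We have shown that the kernel of $R^{\rm ps}[[z_v]]\to\T$ vanishes on $Y_Q$ near $(\rho_0,0)$. So it vanishes on the whole component, and $(\mathrm{tr}\,\rho,0)$ lies in the support of $\cM$. We conclude by (i) and Nakayama's lemma.
\end{pf}

\section{End of the proof of Theorem D}\label{secend}

\subsection{Connecting a smoothing to an automorphic point}
We start with a standard consequence of the theorem of Moret-Bailly \cite{MB}.

\begin{lemma}\label{MBlem}
Let $\pi:G_F\to\Pi$ be a surjection onto a topologically finitely generated, virtually pro-$p$ group. Let $\tilde\Pi$ be an extension of $\Pi$ by a finite $p$-group $\Delta$. Then for some totally real $F'$, the restriction of $\pi$ lifts to a surjection $G_{F'}\to\tilde\Pi$.
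\end{lemma}

\begin{pf}
Divide by an open normal subgroup which meets $\Delta$ trivially and lies in the Frattini subgroup. This reduces us to the case where $\tilde\Pi$ is finite. Let $X$ be the open subset of the regular representation on which $\tilde\Pi$ acts freely, and let $Z$ be the twist of $X/\Delta$ by $\pi$. It is smooth and geometrically connected.

A point of $Z$ over an extension of $F$ gives a lift of $\pi$ over that field, and by Hilbert's Theorem 90 every lift arises in this way. Since $|\Delta|$ is odd, $Z$ has points at all real places. For each $\gamma\in\tilde\Pi$ choose a finite place and an unramified local lift with Frobenius $\gamma$. Moret-Bailly's theorem gives a totally real $F'$, split at these places, and a point of $Z(F')$ close to the chosen local points. The image of the resulting lift meets every conjugacy class, so it is $\tilde\Pi$.
\end{pf}

Call a representation {\it big} if it is irreducible on $G^\infty$ and if the elements acting with distinct eigenvalues are dense in $G^\infty$.

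\begin{prop}\label{ALT}
Let $p>N$, let $\rho,\rho_0:G_F\to\cG_N(\OO)$ have the same reduction, and let $S$ be adapted to both. Assume that:
\begin{itemize}
\item[(i)] $\rho$ is non-resonant and has a smoothing;
\item[(ii)] $\rho_0$ is big and lies in a pure, regular, totally odd polarized compatible system;
\item[(iii)] $\rho|_{D_v}\sim\rho_0|_{D_v}$ for all $v\in S$.
\end{itemize}
Then $\rho$ is pure of weight $0$ at almost all places.
\end{prop}

\begin{pf}
Let $(\Gamma,\varrho)$ be a smoothing, and choose $k$ with $\hat\cE\supset s^kM_N(L[[s]])$. After enlarging $S$ and making a harmless base change, $\varrho$ is unramified outside $S$ and its fibres lie in the $\fU_v(\rho)$. After rescaling $s$ we have $\varrho\equiv\rho\bmod p$. Enlarging $L$, choose $\varpi\neq0$ in $\mathfrak m_\OO$ such that $\varpi^{2k+2}$ divides $p$ and $\rho-\rho_0$. Put
$$A_0=\OO[[s]]\subset A=\OO[[t]],\qquad s=\varpi t,\qquad s_1=\varpi^2 .$$
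The image of $A_0$ in each $A/p^n$ is finite, and $\varrho(s_1)\equiv\rho_0\bmod s_1^{k+1}$.

We shall join $\rho$ to $\rho_0$ by two families in some $Y_Q$, over a larger field.

\smallskip
{\it Step 1: a local family.} Let $R_C$ be the reduced quotient of $\hat\otimes_{v\in S}R_v$ defined by the closure of the component of $\prod_v\fU_v$ which contains $\rho_0$ and $\varrho(s_1)$. Write $R_C$ as a quotient of $\OO[[x_1,\dots,x_g]]$. Its rigid generic fibre is irreducible \cite[Thm. 2.3.1]{Con}. So the two points lift to one connected affinoid $X$ of the normalization.

Enlarging $L$, we have $|x_i|<|\varpi'|<1$ on $X$ for some $\varpi'\in\OO$. Let $B$ be the image of $\OO[[x_i/\varpi']]$ in $\OO(X)$. It is a complete local domain with two $\OO$-points $\beta_0$ and $\beta_1$. It carries lifts $r^B_v$ of $\bar\rho|_{D_v}$ which specialize to $\rho_0$ at $\beta_0$ and to $\varrho(s_1)$ at $\beta_1$. These lifts have finite image modulo each $p^n$. They lie in $\fU_v$ on a Zariski open neighbourhood of the two points.

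\smallskip
{\it Step 2: an abstract group.} Put $\cE_1=\hat\cE\cap M_N(A)$. It contains $t^kM_N(A)$, and
\begin{equation}\label{sat}
t\cE_1\cap p^nM_N(A)=p^nt\cE_1\qquad\text{for all } n.
\end{equation}
Put $\Pi=\Gamma_\emptyset$. By (S2) and (S3), $\varrho$ maps the kernel of $\Gamma\to\Pi$ into $1+t\cE_1$.

Let $\tilde H\subset\cG_N(A_0)\times\Pi$ be the group of pairs $(h,g)$ such that $h(s_1)=\rho_0(g)$ and $h\equiv\varrho(\tilde g)\bmod s^{k+1}$ for some lift $\tilde g\in\Gamma$ of $g$. It surjects onto $\Pi$, and the kernel $\Delta$ satisfies
$$1+s^{k+1}(s-s_1)M_N(A_0)\ \subset\ \Delta\ \subset\ 1+t\cE_1 .$$
Let $H$ be the image of $\tilde H$ in $\cG_N(A)\times\Z_p^\times$, and let $\cE\subset\cE_1$ be the $A$-span of $H^\infty$.

The group $H$ specializes to the image of $\rho$ at $t=0$, and to that of $\rho_0$ at $t=\varpi$. At every other maximal ideal of $A[1/p]$, the group $\Delta$ alone spans $M_N$. So \S\ref{killing} applies to $H$. Moreover $\cE[1/p]=\cE_1[1/p]$. This is clear away from $t=0$, and at $t=0$ it follows from Nakayama's lemma, since $h\equiv\varrho(\tilde g)\bmod t\cE_1$.

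Let $\cE_0$ be the $\OO$-span of $\rho_0(G^\infty)$. Choose $e$ with $p^e\cE_1\subset\cE$ and $p^eM_N(\OO)\subset\cE_0$. Choose $\kappa$ as in Lemma~\ref{detect}, valid both for $H$ and for the image of $(\rho_0,\epsilon)$. Put $n=3\kappa+e+2$ and $n'=2\kappa+1$.

\smallskip
{\it Step 3: base change.} Let $\tilde\Pi$ be the quotient of $\tilde H$ by $\Delta\cap(1+p^{n+e}M_N(A))$. It is an extension of $\Pi$ by a finite $p$-group. By \eqref{sat} it maps to $\cN/(1+p^nt\cE)$.

We make three base changes. First, Lemma~\ref{MBlem} gives $F'$ and a surjection $G_{F'}\to\tilde\Pi$ over $\Pi$. Second, by \cite[Thm. 2.1]{PT}, a pure, regular, totally odd polarized compatible system becomes a sum of automorphic ones after a harmless base change. As $\rho_0$ is irreducible, we may assume that it is automorphic over $F'$. Third, we make a solvable harmless base change, after which $G_{F'}\to\tilde\Pi$ is unramified outside the set $S'$ of places above $S$ and the decomposition groups at $S'$ are as small as we wish.

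From now on $\Gamma_Q$ and $Y_Q$ refer to $(F',S')$. We have obtained
$$r:\Gamma_\emptyset\to\cN/(1+p^nt\cE),$$
and $(r,\epsilon)$ surjects onto $H_n$.

For $v'\in S'$ above $v$, the group $D_{v'}$ is conjugate by some $g\in G_E$ to an open subgroup of $D_v$. Transport $\varrho|_{D_v}$ to $D_{v'}$ and conjugate it by $\varrho(\tilde g)$; call the result $r_{v'}$. It agrees with $r$ modulo $1+t\cE_1$. We take $D_{v'}$ so small that $r$, $r_{v'}$ and $r_v^B$ are trivial on it modulo $p^{n+e}$. (For $r$ this refers to the map $\tilde\Pi\to\cG_N(A/p^{n+e})$.) By \eqref{sat}, $r_{v'}$ is then a lift of $r|_{D_{v'}}$ to $\cN$.

All the ultraprimes below are chosen so that $\rho_0(\phi_v)$ has distinct eigenvalues. This is possible because $\rho_0$ is big.

\smallskip
{\it Step 4: the first family.} Apply Proposition~\ref{lift} to $r$ with $J=(t)$. We obtain a set $Q_1$ and a morphism $\mathrm{Spec}\,A[1/p]\to Y_{Q_1}$. It sends $t=0$ to $(\rho,0)$. It sends $t=\varpi$ to a point $(b,\zeta)$ with
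$$b\rho_0^{-1}\in1+p^{n'}\varpi\cE_0,\qquad \zeta_v\in p^{n'}\varpi\OO .$$
In particular $b$ is irreducible on $\Gamma_{Q_1}^\infty$.

\smallskip
{\it Step 5: the second family.} Put $A'=B[[u]]$ and $\cE'=\cE_0\otimes_\OO A'$. Let $J$ be the ideal of the two points $(\beta_0,u=0)$ and $(\beta_1,u=\varpi)$. Then $J\cap p^{n'}A'=p^{n'}J$. Define
$$r'(g)=\Big(1+\frac u\varpi\big(b(g)\rho_0(g)^{-1}-1\big)\Big)\rho_0(g),\qquad z'_v=\frac u\varpi\,\zeta_v .$$
This is a homomorphism satisfying \eqref{TW} modulo $J\cE'$, and also modulo $p^{n'}\cE'$. Hence it is one modulo $p^{n'}J\cE'$.

On $D_{v'}$, the representations $\rho_0$ and $b$ are the conjugates of $r^B_v(\beta_0)$ and $r_v^B(\beta_1)$ by matrices $k_0$ and $k_1$, and $k_0\equiv k_1\bmod\varpi$. Conjugate $r^B_v$ by $k_0+\frac u\varpi(k_1-k_0)$. The result agrees with $r'$ modulo $J\cE'$, and both are trivial modulo $p^{n'}\cE'$. So it is a lift of $r'|_{D_{v'}}$.

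The constant $\kappa$ remains valid over $A'$, because $\Hom_{A'}(\cE',D)=\Hom_\OO(\cE_0,D)$. Proposition~\ref{lift} now gives $Q_2\supset Q_1$ and an irreducible subset of $Y_{Q_2}$ containing $(\rho_0,0)$ and $(b,\zeta)$.

\smallskip
{\it Step 6: conclusion.} By Corollary~\ref{kill} there is $Q\supset Q_2$ such that $Y_Q$ is regular of dimension $N^2+|Q|$ at $(\rho_0,0)$ and at $(b,\zeta)$. The unique component through $(\rho_0,0)$ contains the second family, hence $(b,\zeta)$. It therefore contains the first family, hence $(\rho,0)$. By Theorem~\ref{RT}, $\rho^{\sss}=\rho_\pi$ over $EF'$ for some $\pi$. No two factors of $\rho$ differ by $\epsilon$, so $\rho$ is pure of weight $0$ by \S\ref{autset}.
\end{pf}

\subsection{Construction of the automorphic point}\label{seeds}
We use two results of \cite{BLGGT}.

\begin{itemize}
\item[(P1)] (Theorem 3.1.2 and its proof.) Let $\bar r:G_F\to\mathrm{GSp}_N(\overline\F_p)$ have multiplier $\bar\epsilon^{1-N}$. After a harmless base change, $\bar r^{\sss}$ comes from a regular algebraic, polarized, cuspidal representation of weight $0$ which is ordinary. The one constructed there is a twist of the Steinberg representation above $p$.
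\item[(P2)] (Theorems 4.3.1 and 4.5.1.) Assume $p\geq2(N+1)$ and $\mu_p\not\subset E$. Let $\bar\Theta$ be of type $\U(N)$, unramified outside $S$ and irreducible on $G_{E(\mu_p)}$. For $v\in S$ let $r_v$ be a lift of $\bar\Theta|_{D_v}$, regular and potentially diagonalizable if $v|p$. Then $\bar\Theta$ has a lift $\Theta$ of type $\U(N)$, unramified outside $S$, such that $\Theta|_{D_v}$ and $r_v$ lie on a common component of the lifting ring (of a potentially crystalline lifting ring if $v|p$). Moreover $\Theta$ is automorphic after a harmless base change.
\end{itemize}

\begin{lemma}\label{mono}
Let $r$ be a regular semisimple representation of $G_E$ of dimension $N$. Let $\mathbf G$ be the Zariski closure of the group generated by its image and the scalars. Then $\mathbf G^0$ contains elements with distinct eigenvalues. Moreover there is a normal subgroup $U$, with $G_E/U$ a subquotient of $\mathfrak S_N$, such that if $r|_U$ is irreducible, then $\mathbf G^0$ is irreducible and contains $r(U)$.
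\end{lemma}

\begin{pf}
By Sen's theorem, a maximal torus $\mathbf T$ of $\mathbf G^0$ has $N$ distinct weights. Its centralizer $\mathbf Z$ in $\mathbf G$ is therefore diagonal. Take $U=r^{-1}(\mathbf G^0\mathbf Z)$. The group $\mathbf Z$ preserves every $\mathbf G^0$-stable subspace, and it acts on $\mathbf G^0$ by inner automorphisms. The claims follow from Schur's lemma.
\end{pf}

\medskip\noindent{\it Proof of Theorem~\ref{thmD} ---} We proceed in three steps.

\smallskip
{\it Step 1: reduction to a symplectic representation.} Choose a CM quadratic extension $E_2/F$ linearly disjoint from $K_0$. Choose a character $\psi_1$ of $G_E$ with $\psi_1\psi_1^c=\epsilon^{1-2N}$, such that the weights of $\psi_1/\psi_1^c$ are very large in absolute value. Choose a character $\psi_2$ of $G_{E_2}$ with $\psi_2\psi_2^c=\epsilon^{2N-1}$. By \cite[\S 1.1]{BLGGT}, $\Ind_E^F(\rho\otimes\psi_1)$ is symplectic with multiplier $\epsilon^{1-2N}$, and
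$$\rho^\sharp=\Ind_E^F(\rho\otimes\psi_1)|_{G_{E_2}}\otimes\psi_2$$
is of type $\U(2N)$ for $E_2/F$. It is admissible.

On $G_{EE_2}$ it is the sum of a twist of $\rho$ and a twist of $\rho^c$. These two summands have no common factor over $EE_2(\mu_{p^\infty})$. Indeed, two such factors would differ by a character with parallel weights, which the choice of $\psi_1$ forbids. Since $E\not\subset E_2(\mu_{p^\infty})$, it follows that $\rho^\sharp$ is non-resonant.

Apply the same construction to $\varrho$. Over $EE_2(\mu_{p^\infty})$, the span of the image is a subalgebra of $\hat\cE\times\hat\cE$ which surjects onto both factors. The two factors have no simple module in common, so the span is the whole product. This gives (S1) and (S2), and (S3) is clear.

It is enough to show that $\rho^\sharp$ is pure of weight $0$. We rename $(E_2,\rho^\sharp,2N)$ as $(E,\rho,N)$. Now $N\geq4$, $p>N^2$, $\mu_p\not\subset E$, and (P1) applies.

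\smallskip
{\it Step 2: a big automorphic lift.} After a harmless base change, (P1) gives an ordinary automorphic $r$ with $\bar r^{\sss}\simeq\bar\rho^{\sss}$. By local-global compatibility above $p$ \cite{Car}, its monodromy operator there is regular nilpotent. So its group $\mathbf G$ contains a regular unipotent element, and is therefore connected and irreducible (see the list in \cite[Thm. 11.6]{Katz}).

Let $U_0$ be the intersection of the open subgroups of index $\leq N!$ in $G_{E,S}$. Then $r$ has the following property:
\begin{quote}
$(*)$\ \ it is irreducible on $U_0$, and each coset of $U_0$ contains an element with distinct eigenvalues.
\end{quote}
This is a Zariski open condition in a Hida family. The points with Iwahori level and arbitrarily large gaps between their weights are Zariski dense in a Hida family through $r$. They are classical, ordinary and crystalline \cite[\S 2]{Ger}. Let $\rho_1$ be such a point satisfying $(*)$, with gaps larger than any difference of two weights of $\rho$.

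By Lemma~\ref{mono}, every component of the group $\mathbf G$ of $\rho_1$ contains a dense open set of elements with distinct eigenvalues. The Zariski closure of the image of any open subgroup of $G^\infty$ contains the derived group of $\mathbf G^0$. So $\rho_1$ is big. By Lemma~\ref{samered} we may assume that $\bar\rho_1=\bar\rho$.

\smallskip
{\it Step 3: exchanging the local components.} By Hilbert irreducibility there is an elliptic curve $C/\Q$ with $\Gal(K_0(C[p])/K_0)=\mathrm{SL}_2(\F_p)$. Let $\bar\Theta$ be a twist of $\mathrm{Sym}^{N-1}C[p]$ of type $\U(N)$. Make a solvable harmless base change, after which $S$ is adapted and $\bar\rho$ and $\bar\Theta$ are trivial at $S$.

Apply (P2) twice, once for $\rho_1$ and once for $\rho$. For $v|p$ take $r_v$ to be the given local representation. For $v\nmid p$ take $r_v$ on the component of $\fU_v$ through it, and on no other component of $R_v[1/p]$. After a harmless base change we obtain automorphic lifts $\Theta_1$ and $\Theta_2$ of $\bar\Theta$. They are pure, so by \S\ref{local} they satisfy
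$$\Theta_1\sim\rho_1\qquad\text{and}\qquad\Theta_2\sim\rho\qquad\text{at each } v\in S.$$
We claim that Proposition~\ref{ALT} applies to $\rho\otimes\Theta_1$ and $\rho_0=\rho_1\otimes\Theta_2$, which have dimension $N^2<p$.

They have the same reduction, and locally $\rho\otimes\Theta_1\sim\Theta_2\otimes\rho_1\sim\rho_0$. The representation $\rho_0$ is regular, and it lies in the tensor product of two automorphic compatible systems.

The group $\mathrm{SL}_2(\F_p)$ is perfect. So the kernel of $(\varrho,\epsilon)$ surjects onto it and acts irreducibly on $\Theta_1$. Therefore $(\varrho\otimes\Theta_1)(\Gamma^\infty)$ spans $\hat\cE\otimes M_N$. It follows that $\rho\otimes\Theta_1$ is non-resonant and that $\varrho\otimes\Theta_1$ is a smoothing.

In the same way, the kernel $G_1$ of $(\rho_1,\epsilon)$ acts irreducibly on $\Theta_2$. So $\rho_0$ is irreducible on $G^\infty$. The projective image of $G_1$ under $\Theta_2$ is an extension of $\mathrm{PSL}_2(\F_p)$ by a pro-$p$ group, so it has no nontrivial quotient of order prime to $p$. Thus $G_1\subset U$ in Lemma~\ref{mono} for $\Theta_2$. The Zariski closure of $\Theta_2(G_1)$ is then an irreducible normal subgroup of $\mathbf G^0$, so it contains the derived group.

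Let $g\in G^\infty$ be such that $\rho_1(g)$ has distinct eigenvalues. Its image in $\mathrm{GL}_2(\F_p)$ lies in $\mathrm{SL}_2(\F_p)$, and the argument just given for $G_1$ shows that $G^\infty\subset U$. So there are $g_1\in G_1$ arbitrarily close to $1$ such that no ratio of two eigenvalues of $\Theta_2(gg_1)$ is $1$ or a ratio of eigenvalues of $\rho_1(g)$. Hence $\rho_0$ is big.

Proposition~\ref{ALT} shows that $\rho\otimes\Theta_1$ is pure of weight $0$. So is $\Theta_1$, hence so is $\rho$. \hfill$\Box$

\section{The existence of smoothings}\label{secsm}

Let $\rho:G_F\to\cG_N(\OO)$ be regular, and let $S$ be adapted. Assume that $\rho$ is uniserial over $L$, with successive factors $V_1,\dots,V_l$ irreducible on $G^\infty$. The factors are distinct, so $\rho(G_E)$ spans the parabolic subalgebra $\fp_0$ which stabilizes the composition series.

Call a place $v\nmid p$ {\it of the first kind} if $\rho$ and $\rho^{\sss}$ are isomorphic on inertia at $v$. Call it {\it of the second kind} if the monodromy of $\rho$ at $v$ has rank one and Frobenius has $N$ distinct eigenvalues. We consider two situations.

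\begin{itemize}
\item[(I)] The $V_i$ are pairwise non-isomorphic on $G^\infty$. Each $v\nmid p$ is of the first or the second kind. We have $\chi(\fp)<0$ for every $G_F$-stable parabolic $\fp$ with $\fp_0\subset\fp\subsetneq\fg$.
\item[(II)] We have $l=3$, and $V_1$ is a character of weight $w\geq2$. On $G^\infty$ we have $V_1\simeq V_3\not\simeq V_2$. Each $v\nmid p$ is of the first kind, and $\chi(\fp_0)\leq-d$.
\end{itemize}

In both situations $\rho$ is non-resonant.

\begin{thm}\label{smoothing}
In situations {\rm (I)} and {\rm (II)}, $\rho$ has a smoothing.
\end{thm}

\begin{pf}
Consider the pairs $(Q,C)$ where $C$ is a reduced irreducible component of $Y_Q$ through $(\rho,0)$. Choose one for which the sum of the generic dimensions of the spans of $\Gamma_Q^E$ and $\Gamma^\infty_Q$ is maximal.

Choose a curve in $C$ through $(\rho,0)$ which meets the open set where both dimensions are generic. A small disc in its normalization gives $\varrho:\Gamma_Q\to\cG_N(\OO[[s]])$ with $\varrho(0)=\rho$ and $z_v\in s\OO[[s]]$. Put $\Gamma=\Gamma_Q\times_{\Gamma_\emptyset}G_F$. Then (S3) holds by construction, and (S2) holds by \eqref{TW}. We suppose that (S1) fails, and contradict \eqref{krull}.

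\smallskip
{\it The general fibre.} Saturate the span of $\varrho(\Gamma_Q^E)$ in $M_N(\OO[[s]][1/p])$. Its fibre at $0$ contains $\fp_0$, so it is parabolic. Parabolic subalgebras are rigid. So this saturation is the stabilizer of a flag, whose graded pieces we call $W_a$.

The Hodge--Tate characters $\nu$ of $\Gamma^E/\Gamma^\infty$ form a countable set. We can therefore choose a point $y=(r,z)$ of the disc with three properties. Both spans have generic dimension at $y$. Frobenius has distinct eigenvalues at the places of the second kind. And any isomorphism $W_{a,y}\simeq W_{b,y}\otimes\nu$ forces $\mathrm{tr}\,W_a=\nu\,\mathrm{tr}\,W_b$ on the whole disc.

Let $\fp$ and $\cA$ be the spans of $r(\Gamma_Q^E)$ and $r(\Gamma_Q^\infty)$. Specializing the last property at $s=0$, we find two possibilities.
\begin{itemize}
\item[($\alpha$)] The $W_{a,y}$ are irreducible and pairwise distinct on $\Gamma_Q^\infty$. A $\Gamma^\infty_Q$-stable subspace is then determined by its factors, so it is $\Gamma_Q^E$-stable. Hence $\cA=\fp$, and $\fp\neq\fg$ because (S1) fails.
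\item[($\beta$)] We are in situation (II), $\fp$ has the type of $\fp_0$, and $W_1/W_3$ is the constant character $V_1/V_3$. Apply the argument of ($\alpha$) to the two subquotients of length $2$. It shows that $\cA$ is the hyperplane of $\fp$ on which the first and last diagonal entries agree. The quotient $\fp/\cA$ is the trivial representation of $\Gamma_Q$, which has $\chi=-d$.
\end{itemize}
The integer $\chi(\fp)$ is constant along the disc. So in both cases $r$ is non-resonant and
\begin{equation}\label{ineq}
\chi(\cA)<\dim\fp/\cA .
\end{equation}

\smallskip
{\it The tangent space.} By Corollary~\ref{kill} choose $Q'\supset Q$ with $\Sel_{Q'}(\cA)=0$. Let $C'\supset C$ be a reduced component of $Y_{Q'}$. By maximality, both spans have constant dimension on $C'$ near $y$. So $\fp$ extends there to a family of parabolic subalgebras.

In case ($\beta$), the ratio of the two outer characters stays trivial on $\Gamma^\infty_{Q'}$ near $y$, for otherwise the span of $\Gamma^\infty_{Q'}$ would be the whole parabolic. This ratio is crystalline with fixed weights, so it is constant.

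Hence every tangent vector of $C'$ at $y$ is, up to a coboundary, a cocycle $x\in Z_{Q'}(\fg)$ with values in $\cA$.

We claim that $x\in Z_{Q'}(\cA)$. This is clear at $Q'$. At $v|p$ it holds because $\cA\otimes B_{\rm cris}$ is an equivariant direct summand of $\fg\otimes B_{\rm cris}$. For $v\nmid p$ in $S$, with inertia group $I$, we must show that the map $H^1(I,\cA)\to H^1(I,\fg)$ is injective on Frobenius invariants.

Suppose that $v$ is of the first kind. We have $\dim\fg^I\leq\dim\cA^I+\dim(\fg/\cA)^I$. The right side can only increase when we specialize to $s=0$ and then semisimplify. It then becomes $\dim(\mathrm{ad}\,\rho^{\sss})^I=\dim\fg^I$. So equality holds, and the map is injective.

Suppose that $v$ is of the second kind, so that $\cA=\fp$. In an eigenbasis of Frobenius the monodromy is the elementary matrix $E_{12}$. The kernel in question is the part of $(\cA\cap[E_{12},\fg])/[E_{12},\cA]$ on which Frobenius acts as it does on $E_{12}$. The eigenvalues are distinct, so the corresponding eigenspace of $[E_{12},\fg]$ is $LE_{12}$. Finally $E_{12}=[E_{11},E_{12}]$, and $E_{11}\in\cA$ because it is a polynomial in Frobenius. This proves the claim.

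The coboundaries of elements of $\fp$ already take values in $\cA$. So \eqref{GW} and \eqref{ineq} give
$$\dim C'\leq\dim Z_{Q'}(\cA)+N^2-\dim\fp\leq N^2+|Q'|+\chi(\cA)-\dim\fp/\cA<N^2+|Q'| .$$
This contradicts \eqref{krull}.
\end{pf}

\section{The application to Selmer groups}

\subsection{Some Euler characteristics}\label{euler}
For a de Rham representation $W$ of $G_E$, put $\chi_E(W)=\chi(\Ind_E^FW)$. This is the number of negative weights of $W$, over all embeddings of $E$, minus $d\dim W$. We use three facts.

\begin{itemize}
\item[(E1)] If $W$ has no negative weight, or has Hodge weight $\geq0$, then $\chi_E(W)\leq0$.
\item[(E2)] If $W$ is regular, then $\chi_E(\End W)=-d\dim W$.
\item[(E3)] Let $W$ be regular of dimension $m$, and view $\Hom(W^\bot,W)$ inside $\mathrm{ad}(W\oplus W^\bot)$. If $W$ has Hodge weight $\geq0$, or if this space has no negative weight, then its $\chi$ is $\leq0$. If $W$ has Hodge weight $-1$, then its $\chi$ is $dm$.
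\end{itemize}

The first two are immediate. For (E3), note that each complex conjugation fixes the antisymmetric matrices, a space of dimension $m(m-1)/2$. If $W$ has Hodge weight $w$, the weights of $\Hom(W^\bot,W)$ at an embedding of $F$ are the $h-h'+w$, where $h,h'$ run over the weights of $W$ at an embedding of $E$ above it.

\subsection{Representations without self-duality}

\begin{thm}\label{RS}
Let $V$ and $\tau$ be admissible of dimensions $n$ and $m$, with $\tau$ of type $\U(m)$. Assume that they are irreducible and non-isomorphic on $G^\infty$, that $p>16(n+m)^2$, and that
$$V\oplus\tau\oplus\tau(-1)\oplus V^\bot(-1)$$
is regular. Assume either that $V$ has Hodge weight $w\geq2$, or that $\tau=1$ and all the weights of $V$ are $\geq2$. Then $H^1_f(E,V\otimes\tau^*)=0$.
\end{thm}

\begin{pf}
Choose a place $u\nmid p$ of $E$, split over $F$, such that $V$, $\tau$ and $\psi_0$ are unramified at $u$ and $u^c$. Let $\psi$ be the product of $\psi_0$ and a finite order character ramified at $u$ but not at $u^c$. Put
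$$V_1=V\otimes\psi,\qquad V_2=\tau\otimes\psi,\qquad V_3=V_2^\bot,\qquad V_4=V_1^\bot .$$
These are pairwise non-isomorphic on $G^\infty$, and their sum is regular. Moreover $V_3$ is a finite order twist of $V_2(-1)$. Restriction is injective on Selmer groups, so after a harmless base change we may assume that there is an adapted $S$.

Suppose that the Selmer group is nonzero. We get a non-split extension $0\to V_1\to X\to V_2\to0$ which is crystalline above $p$ and split on inertia elsewhere. The representation $X\oplus X^\bot$ is of type $\U(N)$, with $N=2(n+m)$. Consider the $G_F$-module $\fz=\Hom(X^\bot,X)$.

By regularity, Sen's theorem and Chebotarev's theorem, there are infinitely many split places $v\notin S$ at which Frobenius has $N$ distinct eigenvalues and $V_3\simeq V_2(-1)$. At such a place, $\fz$ has a direct summand $\ell_v\simeq L(1)$ which is spanned by a map of rank one and has nonzero image in $\Hom(V_3,V_2)$. Relax the unramified condition at $v$ by adding the line $H^1(F_v,\ell_v)$.

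By the Greenberg--Wiles formula, the dimension of the Selmer group of $\fz$ tends to infinity with the number of relaxed places. It eventually exceeds $\dim H^1_f(F,\fz)$. So this group contains a class $\eta$ which is ramified at one of the relaxed places at least.

The class $\eta$ defines a representation $\rho$ of type $\U(N)$, an extension of $X^\bot$ by $X$. The extension of $V_3$ by $V_2$ inside $\rho$ is ramified, hence non-split. So $\rho$ is uniserial with factors $V_1,\dots,V_4$. It is crystalline with potentially diagonalizable factors, hence admissible \cite[\S 1.4]{BLGGT}. The relaxed places where $\eta$ ramifies are of the second kind, and all other $v\nmid p$ are of the first kind.

There are three parabolic subalgebras to consider: the stabilizer of $X$, that of $V_1$ and its orthogonal, and their intersection. By (E1) and (E3), the three numbers
$$\chi_E(\Hom(V_2,V_1)),\qquad\chi_E(\Hom(V_3,V_1)),\qquad\chi(\Hom(V_4,V_1))$$
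are $\leq0$. By (E2) and (E3), the remaining graded pieces of the three parabolics contribute respectively
$$-d(n+m)+dm,\qquad -dn+0,\qquad -dn-dm+dm .$$
So $\chi(\fp)\leq-dn<0$ in each case, and we are in situation (I).

By Theorems~\ref{smoothing} and~\ref{thmD}, $\rho$ is pure of weight $0$. But $\det V_1$ is an algebraic character of positive weight, as one sees from its Hodge--Tate weights. This is a contradiction.
\end{pf}

\subsection{Proof of Theorem B}
Soul\'e's theorem states that $H^2(G_{K,S},\Q_p(j))=0$ for every number field $K$ and every $j\geq2$ \cite{Sou}.

Suppose first that $V$ is trivial on $G^\infty$. Then $V$ is a finite order twist of $\epsilon^{-k}$ with $k\geq1$. Its local groups $H^1_f$ vanish, so $H^1_f(E,V)$ is dual to a subspace of $H^2(G_{E,S},V^*(1))=0$. We exclude this case from now on. Cases (a) and (b) are then Theorem~\ref{RS} with $\tau=1$.

In case (c) write $V=\tau^*\otimes\psi$, with $\tau$ of type $\U(n)$ and $\psi$ of weight $w$. As $0$ is not a weight of $V$, the representation $\psi\oplus\tau\oplus\psi^\bot$ is regular. It is of type $\U(n+2)$. We may assume that there is an adapted $S$. The unipotent radical of the parabolic subgroup stabilizing $\psi\subset\psi\oplus\tau$ is a central extension of $\Ind_E^FV$ by the line $\fz=\Hom(\psi^\bot,\psi)$.

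A nonzero class in $H^1_f(E,V)$ gives a homomorphism to this parabolic modulo $\fz$. At each $v\in S$ it has a lift which is crystalline if $v|p$, and isomorphic on inertia to $\psi\oplus\tau\oplus\psi^\bot$ otherwise. Indeed $H^1_f$ is right exact on crystalline representations, and on sequences which split on inertia.

By Lemma~\ref{PT}, the obstruction to a global lift with these local properties is a linear form on $H^1(G_{F,S},\fz^*(1))$. The character $\fz^*(1)$ is totally even, and it is a finite order twist of $\epsilon^{w+1}$. Its $H^0$ vanishes, its $H^2$ vanishes by Soul\'e's theorem, and so its $H^1$ vanishes by Tate's Euler characteristic formula.

We obtain an admissible uniserial $\rho$ with factors $\psi,\tau,\psi^\bot$, for which all $v\nmid p$ are of the first kind. By \S\ref{euler},
$$\chi(\fp_0)=-d+\chi_E(V)+\chi(\fz)\leq-d .$$
So we are in situation (I) or (II), according as $\psi$ and $\psi^\bot$ differ on $G^\infty$ or not. Since $4(n+2)^2\leq16(n+1)^2<p$, Theorems~\ref{smoothing} and~\ref{thmD} show that $\psi$ has weight $0$. This is a contradiction. \hfill$\Box$

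\subsection{Proof of Theorems A and C}
Suppose that $p$ is unramified in $E$, so that $E\not\subset F(\mu_p)$. Let $V$ be irreducible, regular, and crystalline with weights in an interval of length $\leq p-2$. Then $V$ is admissible \cite[Lemma 1.4.3]{BLGGT}. It is irreducible on $G^\infty$, because a nontrivial finite order character of $G_E/G^\infty$ is ramified above $p$. The same holds for all Tate twists of $V$.

For Theorem A, take $E=K$ if $K$ is CM. Otherwise take for $E$ a CM quadratic extension of $K$ unramified above $p$. It suffices to treat each irreducible factor $W_0$ of $W|_{G_E}$. The weights of $V=W_0^*(1-j)$ are $\geq j-1-i\geq2$, so $H^1_f(E,V)=0$ by Theorem B. By Poitou--Tate duality, $H^2(G_{E,S},W_0(j))$ then injects into the sum of the duals of the $H^0(E_v,V)$ for finite $v\in S$.

These groups vanish. For $v|p$ this is because $0$ is not a Hodge--Tate weight of $V$. For $v\nmid p$, the Frobenius eigenvalues on $H^i(X_{\overline K},\overline\Q_p)$ are Weil numbers of weights in $[0,2i]$, by alterations and the weight spectral sequence \cite{Sai}. So those on $V$ have weight $\geq2(j-1-i)>0$.

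For Theorem C, the main theorem of \cite{AHTW1} and its corollary show that $r_p(\Pi)$ is crystalline when $\Pi$ is unramified above $p$, with the regular weights prescribed by $\Pi_\infty$. So for large $p$, Theorem B applies to the factors of $V$ and gives $H^1_f(E,V)=0$.

By Clozel's purity lemma $V$ has a Hodge weight $w$, and $w\geq2$ in all cases. The Greenberg--Wiles formula gives
$$\dim H^1_f(E,V^*(1))=-\chi_E(V)=\#\{h:\ 0\leq h\leq w\}.$$
Here $h$ runs over the weights of $V$ at one embedding in each conjugate pair. This number is the order of the pole at $s=0$ of the archimedean factor $\prod_h\Gamma_{\mathbb C}(s-\min(h,w-h))$. The completed $L$-function has neither a zero nor a pole at $s=0$, because the functional equation takes this point into the domain of absolute convergence. So the number is $\mathrm{ord}_{s=0}L(V,s)$. \hfill$\Box$

\end{document}
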